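\documentclass[12pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ev}{ev}

\title[Rational plane curves over local fields]{Rational plane curves over local fields: existence, abundance, and the expected count}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Through $3d-1$ generic real points there pass factorially many real rational curves of degree $d$. We prove a counterpart over every non-archimedean local field $K$, where no signed count provides a lower bound. It applies to every roughly equidistributed configuration, hence to all but an exponentially small proportion of configurations. For random points, the number of curves defined over $K$ agrees with the Kontsevich number up to an exponential factor. If the residue field has $q$ elements, the number is $(3d-1)!/(\log(3q/2e)+o(1))^{3d-1}$, as $d\to\infty$ and then $q\to\infty$. The expected number leaves the value $1$, predicted by Chebotarev's theorem, when $8^d$ becomes comparable to $q$. The lower bounds come from lifting trees of curves from the residue field. The matching upper bound comes from a Coulomb gas integral, expanded over trees of discs.
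\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over the real numbers, signed counts guarantee that many enumerative problems have real solutions. In this paper we look for such guarantees over $p$-adic fields, for the basic problem of tropical enumerative geometry: plane curves through points.

Let $N_d$ be the number of complex rational curves of degree $d$ through $3d-1$ generic points. It equals $(3d-1)!$ up to a factor exponential in $d$ \cite{DI}. If the points are real, Welschinger's invariant \cite{Wel} bounds the number of real curves from below. Using Mikhalkin's correspondence theorem \cite{Mi}, Itenberg, Kharlamov and Shustin showed that the logarithm of this bound is asymptotic to $\log N_d$ \cite{IKS}.

For other fields there are two lines of work. The first refines the count to an element of the Grothendieck--Witt ring \cite{KLSW, JPP}. This does not force a rational solution: for fixed $d\geq 3$, Chebotarev's theorem gives infinitely many primes $p$ for which a positive proportion of configurations over $\mathbb{Q}_p$ have none. The second decides rationality over a Henselian field from the tropicalization, as Markwig, Payne and Shaw do for bitangents to quartics \cite{MPS}. This needs tropically generic input. Over a fixed local field, a large configuration of points is almost never tropically generic. We show that it nevertheless has very many rational solutions, and that the reason is the finiteness of the residue field.

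\medskip

In what follows, $K$ is a non-archimedean local field of any characteristic, whose residue field $k$ has $q$ elements. For a generic configuration $P$ of $n=3d-1+g$ points of $\PP^2(K)$, let $N_K(P)$ be the number of curves of degree $d$ and genus $g$ through $P$ that are defined over $K$ (see Section~\ref{sec-generic}). Unless stated otherwise, $g=0$. Random points are independent and follow the $\mathrm{GL}_3$-invariant measure described in Section~\ref{sec-field}.

\subsection*{Existence of curves over the ground field}
Our first result depends only on the reductions of the points, and is uniform in the field.

\begin{theorem}[Theorem~\ref{thm-exist}]\label{intro-exist}
There is an absolute constant $C$ with the following property. Let $0\leq g\leq d/40$, and let $P$ be a generic configuration of $n=3d-1+g$ points of $\PP^2(K)$. If no point of $\PP^2(k)$ is the reduction of more than $n/(Cq)$ of them, then $N_K(P)\geq 1$.
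\end{theorem}

\noindent For instance, it suffices that $n\geq Cq$ and that the reductions are distinct.

The proof uses the fact that a large subset of a finite plane contains many collinear triples. We arrange all the reduced points on a union of lines at which the evaluation map is \'etale, and lift. Lifting rigid trees of rational curves from a finite field is an idea of Bogomolov, Hassett and Tschinkel \cite{BHT}, developed by Li and Liedtke \cite{LL}, in the setting of K3 surfaces. Our way of using up the last points is an instance of the absorbing method from combinatorics.

\subsection*{Abundance over every local field}
Theorem~\ref{intro-exist} is empty for small $q$. By letting points collide in the special fiber, we obtain the analogue of the theorem of \cite{IKS} for all $K$, including $\mathbb{Q}_2$.

\begin{theorem}[Theorem~\ref{thm-abundance} and Corollary~\ref{cor-random}]\label{intro-abundance}
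Let $p_1,p_2,\ldots$ be random points of $\PP^2(K)$ and let $P_d=(p_1,\ldots,p_{3d-1})$. There is a constant $c=c(q)>0$ such that, for large $d$, the probability that $N_K(P_d)=0$ is at most $e^{-cd}$. Almost surely,
\[
c^dN_d\leq N_K(P_d)\leq N_d
\]
for all large $d$. In particular, $\log N_K(P_d)\sim\log N_d\sim 3d\log d$.
\end{theorem}

\noindent The underlying statement is deterministic. It requires only that the points are roughly equidistributed modulo a fixed power of the maximal ideal.

\subsection*{The growth rate and the expected count}
For large $q$ we determine the exponential factor.

\begin{theorem}[Theorem~\ref{thm-rate}]\label{intro-rate}
For every $\varepsilon>0$ there is a $q_0$ such that, if $q\geq q_0$, then almost surely
\[
\frac{n!}{\big(\log\frac{3q}{2e}+\varepsilon\big)^{n}}\ \leq\ N_K(P_d)\ \leq\ \frac{n!}{\big(\log\frac{3q}{2e}-\varepsilon\big)^{n}},\qquad n=3d-1,
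\]
for all large $d$.
\end{theorem}

The curves that produce the lower bound reduce to trees whose components carry about $\log q$ points each. In the constant, $3$ comes from a congruence on the number of points on a component, $2$ from the two orientations of a node, and $e$ from the enumeration of trees.

Expected numbers of $p$-adic solutions were studied by Evans \cite{Ev}, Ait El Manssour and Lerario \cite{AL}, and B\"urgisser, Kulkarni and Lerario \cite{BKL}. See \cite{GWY} for a general Chebotarev theorem over $p$-adic fields. For linear spaces on complete intersections, the expected number tends to $1$ as $p\to\infty$ \cite{AL}. The same holds here for fixed $d$, and we find where this behavior ends.

\begin{theorem}[Theorem~\ref{thm-threshold}]\label{intro-threshold}
Let $K$ and $d$ vary so that $d\to\infty$ and $8^d/q\to\lambda<\infty$. Then the expected value of $N_K(P_d)$ tends to $1+\lambda/6$.
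\end{theorem}

\begin{remark}
The real theorem holds for every generic configuration, and in this respect our results fall short of it. We do not know whether, for fixed $K$ and large $d$, every generic configuration has a solution over $K$. For example, our methods do not apply when all the points lie on a very short analytic arc.
\end{remark}

\subsection*{Organization of this paper}
Section~\ref{sec-prelim} fixes conventions. Section~\ref{sec-lift} contains the lifting theorem and the proofs of Theorems~\ref{intro-exist} and~\ref{intro-abundance}. In Section~\ref{sec-mean} we bound the expected count by a sum over trees. Section~\ref{sec-rate} supplies the matching lower bounds. Two lattice computations are carried out in the Appendix.

\section{Preliminaries}\label{sec-prelim}

\subsection{Field conventions}\label{sec-field}
Let $R\subset K$ be the valuation ring and $\pi$ a uniformizer, with $|\pi|=1/q$. Vectors carry the maximum norm, and $R$ has measure $1$. Put $Q=q^2+q+1$. The form
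\[
\omega=y_0\,dy_1\wedge dy_2+y_1\,dy_2\wedge dy_0+y_2\,dy_0\wedge dy_1
\]
defines a $\mathrm{GL}_3(R)$-invariant measure $|\omega|/\|y\|^3$ on $\PP^2(K)$, of mass $Q/q^2\geq 1$. Random points follow its normalization. A \emph{flag} is a point of $\PP^2(k)$ together with a $k$-line through it.

\subsection{Generic configurations}\label{sec-generic}

\begin{definition}[Generic configuration]
A configuration $P=(p_1,\ldots,p_n)$, with $n=3d-1+g$, is \emph{generic} if the following hold over $\overline K$.
\begin{enumerate}
\item The points are distinct, and lie on only finitely many irreducible curves of degree $d$ and geometric genus $g$.
\item If an irreducible curve of degree $a\leq d$ and geometric genus $h$ contains $b$ of the points, then $b\leq 3a-1+h$. If equality holds, then the curve is smooth at these points.
\end{enumerate}
We write $N_K(P)$ for the number of curves of degree $d$ through $P$ that are birational images, over $K$, of a smooth geometrically connected projective curve of genus $g$.
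\end{definition}

In every characteristic, irreducible curves of degree $a$ and geometric genus $h$ form a family of dimension at most $3a-1+h$ \cite{Ty}. A dimension count shows that the generic configurations contain a dense Zariski open set, so they have full measure. For $g=0$ we have $N_K(P)\leq N_d$. In positive characteristic, this holds because isolated solutions lift to characteristic zero.

\subsection{Unramified maps over the residue field}
An unramified map $\PP^1\to\PP^2$ is birational onto its image, since $\PP^1$ has no nontrivial unramified quotient.

\begin{lemma}\label{lem-count}
There are $(1+O(a/q))\,q^{3a+2}$ unramified maps $f\colon\PP^1_k\to\PP^2_k$ of degree $a\geq1$. Given a flag $(y,\ell)$, those with $f(\infty)=y$ whose tangent line at $\infty$ is not $\ell$ form $(1+O(a/q))\,q^{3a-2}$ orbits under affine reparametrization.
\end{lemma}

\begin{proof}
The case $a=1$ is clear, so let $a\geq2$. A triple $F=(F_0,F_1,F_2)$ of polynomials of degree at most $a$ defines such a map if $F_0F_1'-F_1F_0'$ and $F_0F_2'-F_2F_0'$, viewed as binary forms of degree $2a-2$, have no common zero. Their vanishing at a given point is a condition of codimension two on $F$. So their resultant is a nonzero polynomial in $F$, of degree less than $8a$, and it vanishes on a proportion at most $8a/q$ of the $q^{3a+3}$ triples. This gives the first statement. The second follows because $\mathrm{GL}_3(k)$ is transitive on flags and the affine group acts freely.
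\end{proof}

\section{Lifting rigid curves from the residue field}\label{sec-lift}

\subsection{Rigid curves and their lifts}

\begin{definition}[Rigid curve]\label{def-rigid}
Let $X$ be a connected nodal curve obtained by gluing distinct copies of $\PP^1_k$ at $k$-points. Let $f\colon X\to\PP^2_k$ be unramified, and let $Z$ be an effective divisor in the smooth locus of $X$, the \emph{marks}. We call $(X,f,Z)$ \emph{rigid} if each node can be \emph{charged} to one of its two components in such a way that
\begin{enumerate}
\item the resulting orientation of the dual graph has no directed cycle, and
\item a component of degree $a$ to which $c$ nodes are charged carries marks of total degree $3a-1+c$.
\end{enumerate}
A \emph{rigid tree} is a rigid curve of arithmetic genus $0$ whose marks are distinct $k$-points. A \emph{free point} is a smooth unmarked $k$-point.
\end{definition}

At a node, being unramified means that the two branches have different tangent lines. Different components may have the same image. A rigid curve of degree $d$ and arithmetic genus $g$ has $\deg Z=3d-1+g$.

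\begin{example}\label{ex-chain}
Take a chain of lines, with two marks on the first and three on each of the others. Charging each node to the later of its two lines shows that the chain is rigid. It stays rigid if we add a mark to one line and remove a mark from a later one: charge the nodes between these two lines to the earlier line instead.
\end{example}

Condition (1) is the familiar description of non-effective divisors of degree $g-1$ by acyclic orientations \cite{BN}. Unlike the tropical bitangents of \cite{MPS}, rigid curves lift without extracting any roots.

\begin{theorem}\label{thm-lift}
Let $P$ be a generic configuration of $3d-1+g$ points of $\PP^2(K)$. Partition $P$ into subsets, and let $\mathcal Z$ be the disjoint union of their closures in $\PP^2_R$. Let $(X,f,Z)$ be a rigid curve of degree $d$ and arithmetic genus $g$, with an isomorphism $\mathcal Z_k\cong Z$ over $\PP^2_k$.

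Then $(X,f)$ lifts to a curve counted by $N_K(P)$. The lift determines $(X,f)$, together with the points of $X$ to which the $p_i$ specialize, up to isomorphism.
\end{theorem}

\begin{proof}
The normal sheaf of $f$ is the line bundle $\mathcal N=\omega_X\otimes f^*\cO(3)$. By Serre duality, $H^1(\mathcal N(-Z))$ is dual to $H^0(f^*\cO(-3)(Z))$. Order the components so that every node is charged to the later of its two components. On a component that meets the earlier ones in $c$ points, the bundle $f^*\cO(-3)(Z)$ has degree $c-1$. By induction, every global section vanishes on every component. Hence $H^1(\mathcal N(-Z))=0$.

Suppose that $(X,f)$ has been lifted flatly over $R/\pi^m$, together with an embedding of $\mathcal Z$ into the curve over $\PP^2$. \'Etale locally, $f$ is the inclusion of a curve $\{h=0\}$, and a lift over $R/\pi^{m+1}$ is given by a lift $h'$ of $h$. The embedding of $\mathcal Z$ lifts, necessarily uniquely, exactly when $h'$ vanishes on $\mathcal Z$. As $\mathcal Z$ is flat, the restriction of $h'$ lies in $\pi^m\cO_{\mathcal Z}/\pi^{m+1}\cO_{\mathcal Z}\cong\cO_Z$. We can make it zero by changing $h'$, and the remaining choices form a torsor under $\mathcal N(-Z)$. The lifts have no infinitesimal automorphisms, so they glue because $H^1(\mathcal N(-Z))=0$. Since $f^*\cO(1)$ is ample, the resulting formal curve is algebraic.

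Its generic fiber is a connected nodal curve of arithmetic genus $g$, with a finite map of degree $d$ whose image contains $P$. Let the images of its $r$ geometric components have degrees $a_j$ and geometric genera $h_j$. Genericity gives
\[
3d-1+g\leq\sum_j(3a_j-1+h_j)\leq 3d-r+g.
\]
So $r=1$, $a_1=d$ and $h_1=g$. Thus the generic fiber is smooth and maps birationally onto its image, which is smooth at each $p_i$. The image therefore determines the marked generic fiber. The last claim follows from the uniqueness of limits of stable maps.
\end{proof}

\begin{corollary}\label{cor-label}
Let $P$ be generic. Suppose there are $S$ non-isomorphic rigid curves of degree $d$ and genus $g$ whose marks are distinct $k$-points mapping onto the reduction of $P$, as a multiset. Then $N_K(P)\geq S\cdot n!/(d\,Q^n)$.
\end{corollary}

\begin{proof}
Partition $P$ into single points. If $n_y$ of them reduce to $y$, there are $\prod_y n_y!\geq n!/Q^n$ ways to match $P$ with the marks. An automorphism of $(X,f)$ that preserves a component is the identity on it, hence on its neighbors, hence on $X$. So there are at most $d$ automorphisms.
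\end{proof}

\subsection{Chains of lines}

\begin{proposition}\label{prop-chain}
There is an absolute constant $C$ with the following property. Let $A$ be a multiset of $m>0$ points of $\PP^2(k)$ in which no point occurs more than $m/(Cq)$ times.
\begin{enumerate}
\item If $m=3d-1+g$ with $0\leq g\leq d/40$, there is a rigid curve of degree $d$ and genus $g$ whose marks are distinct $k$-points with image $A$.
\item If $m=3d$, then at any free point of any rigid tree one can attach a tree of $d$ lines, whose marks have image $A$, so that the result is a rigid tree.
\end{enumerate}
\end{proposition}

\begin{proof}
The hypothesis forces $Q\geq Cq$ and $m\geq Cq$, so $q$ and $d$ are large if $C$ is. In case (2) put $g=0$. Let $u=\lfloor d/40\rfloor$. We first build a chain of lines $\ell_1,\ldots,\ell_{d-u}$, with nodes $o_j=\ell_{j-1}\cap\ell_j$. The lines $\ell_{10},\ell_{20},\ldots,\ell_{10(g+u)}$ get four marks from $A$. The others get three, except that $\ell_1$ gets two in case (1). This will leave exactly $2u\geq m/100$ elements of $A$. Hence at least $Cq/100$ distinct points remain available at every step.

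To start, let $(o_1,\ell_0)$ be any flag in case (1), and the tangent flag at the free point in case (2). Call $o_j$, $o_{j+1}$ and the marks on $\ell_j$ the \emph{special points} of $\ell_j$. At step $j$, consider the ten preceding lines, or all preceding lines if there are fewer. Call their special points and their pairwise intersections \emph{recent}. Let $U$ be the union of these lines and of all lines joining two recent points.

The set $U$ is a union of a bounded number of lines. So, for large $C$, more than $3(q+1)$ distinct available points lie outside $U$. Some line $\ell_j$ through $o_j$ contains four of them, and we choose its marks among these. Since $\ell_j\not\subset U$, it contains no recent point except $o_j$. Choose for $o_{j+1}$ an unmarked $k$-point of $\ell_j$ outside $U$.

Any nine consecutive lines of the chain then have the following properties.
\begin{itemize}
\item[(a)] They are distinct, and no three are concurrent.
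\item[(b)] A special point of one lies on another only if it is their common node.
\item[(c)] Any other line contains at most two of their special points.
\end{itemize}
For (c), note that three special points on another line would have been chosen at three different steps, and the last one would lie in $U$.

Charge $o_j$ to $\ell_j$ whenever it is a node. Each line with four marks must receive one more charge. For $1\leq i\leq g$, glue $\ell_{10i}$ to $\ell_{10i-2}$ at their intersection, which is not special by (b), and charge this node to $\ell_{10i}$. This creates $g$ cycles, none of them directed.

No point occurs more than $u$ times among the remaining $2u$ elements of $A$, so they split into $u$ pairs of distinct points. Assign one pair $\{y,y'\}$ to each $i$ with $g<i\leq g+u$, and let $\ell$ be the line joining $y$ and $y'$. Consider the nine lines $\ell_{10i},\ldots,\ell_{10i+8}$. By (b) and (c), at most four of them have a special point on $\ell$. By (a), at most four contain $y$ or $y'$. So one of them, say $\ell_j$, meets $\ell$ in a single point that is neither special nor equal to $y$ or $y'$. Attach $\ell$ there, with marks $y$ and $y'$, and charge the new node to $\ell_j$. Finally, charge each of $o_{10i+1},\ldots,o_j$ to the earlier of its two lines. The result is rigid.
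\end{proof}

\begin{theorem}\label{thm-exist}
Let $0\leq g\leq d/40$ and let $P$ be a generic configuration of $n=3d-1+g$ points. If at most $n/(Cq)$ of them have any given reduction, then $N_K(P)\geq\max\{1,\ n!/(d\,Q^n)\}$.
\end{theorem}

\begin{proof}
Combine Proposition~\ref{prop-chain}(1) with Corollary~\ref{cor-label}.
\end{proof}

From now on $g=0$ and $n=3d-1$.

\subsection{Lifting over arbitrary residue fields}
A line over $\mathbb F_2$ has no room for two nodes and three distinct marks. We therefore put all the marks of a line at one point.

\begin{definition}[Cluster]
A finite subset of $\PP^2(K)$ is a \emph{cluster along the flag $(y,\ell)$} if the special fiber of its closure is a subscheme of $\ell$ supported at $y$.
\end{definition}

A subset of a cluster is a cluster along the same flag. Two distinct points with the same reduction form a cluster along some flag.

\begin{example}\label{ex-cluster}
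For $1\leq i\leq12$, let $(x_i,y_i)\equiv(\pi^i,0)$ modulo $\pi^{67}$. The denominators $\prod_{j\neq i}(x_i-x_j)$ in Lagrange's formula have valuation at most $66$. So the twelve points lie on a curve $y=h(x)$ with $h\in\pi R[x]$, and they form a cluster.
\end{example}

Let $Q'$ be the number of points of $\PP^2(R/\pi^{67})$. We call their preimages in $\PP^2(K)$ \emph{cells}.

\begin{theorem}\label{thm-abundance}
There are positive constants $c,\eta_0,d_0$, depending only on $q$, with the following property. Let $d\geq d_0$ and $0\leq\eta\leq\eta_0$. If $P$ is generic and every cell contains at least $(1-\eta)n/Q'$ of its points, then
\[
N_K(P)\geq c^d\,\lfloor(1-\eta)n\rfloor!.
\]
\end{theorem}

\begin{proof}
Implied constants depend only on $q$.

\emph{Clusters.} The group $\mathrm{GL}_3(R/\pi^{67})$ is transitive on cells and on flags. Use each translate of the twelve cells of Example~\ref{ex-cluster} equally often. This gives disjoint clusters of size $12$, equally many along each flag, which cover all but $\eta n+O(1)$ points of $P$. Whenever an odd number of uncovered points reduce to some $y\in\PP^2(k)$, shrink one cluster at $y$ to size $3$. Now the uncovered points can be split into clusters of size $2$. Let $n_\varphi$ be the total size of the clusters along the flag $\varphi$. If $\Phi$ is the number of flags, then $n_\varphi=n/\Phi+O(\eta n+1)$.

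\emph{The chain.} Consider the directed graph whose vertices are ordered triples $(u,y,v)$ of distinct collinear $k$-points, with an arrow from $(u,y,v)$ to $(v,y',w)$ whenever the two lines differ. It is vertex transitive, so all in- and outdegrees agree. Two vertices ending in $v$ have a common successor, since at least three lines pass through $v$. For $w\neq v$, some vertex ending in $v$ has a successor ending in $w$. So the graph is connected and has an Euler circuit.

Repeat this circuit periodically and take its first $d$ vertices. We obtain a chain of $d$ lines, each with a \emph{slot} at its point $y$. There are $d/\Phi+O(1)$ slots along each flag.

\emph{Sizes.} Give the first slot size $2$ and the others size $3$. A \emph{transfer} uses two consecutive periods, not used before and not containing the first slot. It raises a slot in the first period to size $4$ and lowers a slot in the second to size $2$. The flags of the two slots are arbitrary and may coincide. By Example~\ref{ex-chain}, the chain with marks of these multiplicities stays rigid. With $O(\eta n+1)$ transfers we arrange that, for every $\varphi$, the sizes along $\varphi$ add up to $n_\varphi$, and that there are at least as many slots of size $2$ as clusters of size $2$. There are enough periods if $\eta_0$ is small and $d_0$ is large.

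\emph{Matching.} Put the clusters of sizes $2$ and $3$ into slots of the same size and flag. The remaining slots along $\varphi$ have total size divisible by $12$, and all but $O(\eta n+1)$ of them have size $3$. The other sizes have sum divisible by $3$, so they can be grouped as $(2,4)$, $(2,2,2)$ and $(4,4,4)$. Adding slots of size $3$, we divide all remaining slots into groups of total size $12$. Split one cluster of size $12$ among the slots of each group. A cluster of size $b$ along $(y,\ell)$ specializes to the divisor $b\cdot y$ on $\ell$, so Theorem~\ref{thm-lift} applies.

\emph{Counting.} The clusters of size $12$ contain $n'\geq(1-\eta)n-O(1)$ points. We may permute these points within their cells, in at least $n'!/(Q')^{n'}$ ways. The lift determines which points lie on which line, up to reversing the chain. So at most $2\cdot24^d$ permutations give the same curve, and the bound follows.
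\end{proof}

\begin{corollary}\label{cor-random}
Theorem~\ref{intro-abundance} holds.
\end{corollary}

\begin{proof}
By Hoeffding's inequality, the hypothesis of Theorem~\ref{thm-abundance} fails with probability at most $Q'\exp(-2\eta^2n/Q'^2)$. Taking $\eta=\eta_0$ gives the first claim. For $\eta=n^{-1/3}$ these probabilities are summable, and $\lfloor(1-\eta)n\rfloor!\geq2^{-n}n!$ for large $n$. The second claim follows from the Borel--Cantelli lemma and \cite{DI}.
\end{proof}

\section{The expected count and trees of discs}\label{sec-mean}

Let $d\geq2$, and write $\EE N_K$ for the expected value of $N_K(P_d)$. We express it through the partition function of a log-Coulomb gas in the field of a polynomial map. For expansions of non-archimedean log-gases over trees of discs, see Sinclair \cite{Si} and Webster \cite{Web}. Here the external field is also integrated over.

\subsection{The Jacobian of the evaluation map}
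Let $V$ be the affine space, of dimension $n+4$, of triples $F$ of polynomials of degree at most $d$ in $t$. The automorphism group $G$ of the pair $(\PP^1,\cO(d))$ is an extension of $\mathrm{PGL}_2$ by $\mathbb G_m$, and it acts on $(\PP^1)^n\times V$. An integral basis of its Lie algebra acts on $V$ by the vector fields
\[
\xi_1=F,\qquad\xi_2=F',\qquad\xi_3=tF',\qquad\xi_4=t^2F'-d\cdot tF.
\]
For $F,H\in V$, the polynomial $W_F(H)=\det(F,F',H)$ has degree less than $n$. We view its coefficients $w_0,\ldots,w_{n-1}$ as $1$-forms on $V$. They annihilate the $\xi_j$. Hence, writing $\iota_\xi$ for contraction with all four fields and $dF$ for the volume form of $V$,
\begin{equation}\label{eq-D}
w_0\wedge\cdots\wedge w_{n-1}=D(F)\,\iota_\xi\,dF
\end{equation}
for a rational function $D$ over $\mathbb Q$. It is homogeneous of degree $6d-6$. It is invariant under $\mathrm{SL}_2$, because $W$ is a covariant. Let $\Delta$ denote the Vandermonde determinant.

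\begin{lemma}\label{lem-jac}
The function $D$ is a polynomial with integer coefficients. On $\mathbb A^n\times V$, let $\Omega$ be the wedge product of the pullbacks of $\omega$ under the $n$ maps $(t_1,\ldots,t_n,F)\mapsto F(t_i)$, and let $\tilde\xi_j$ be the vector fields of the $G$-action. Then
\[
\Omega=\pm\Delta(t_1,\ldots,t_n)\,D(F)\ \iota_{\tilde\xi}(dt_1\wedge\cdots\wedge dt_n\wedge dF).
\]
\end{lemma}

\begin{proof}
The action only rescales each vector $F(t_i)$, so the $2n$-form $\Omega$ is annihilated by the $\tilde\xi_j$. Thus $\Omega=J\,\iota_{\tilde\xi}(dt_1\wedge\cdots\wedge dt_n\wedge dF)$ for a rational function $J$. Over $\mathbb Z$, the $\tilde\xi_j$ are independent wherever $F\neq0$ and three of the $t_i$ are distinct. The complement of this locus has codimension at least two, so $J$ is a polynomial with integer coefficients.

The part of the $i$-th factor of $\Omega$ that involves $dt_i$ is $dt_i\wedge\sum_jt_i^jw_j$. Comparing the terms that involve every $dt_i$ gives $J=\pm\Delta D$. As $\Delta$ has a coefficient equal to $1$, the function $D$ is an integral polynomial.
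\end{proof}

\subsection{The tree of a marked map}
By a \emph{disc} we mean a set $B=c+\pi^jR\subseteq R$. The \emph{parent} $B^+$ of a proper disc is the next larger one. Write $\|F\|_B$ for the largest norm of a coefficient of $F(c+\pi^jt)$. Given $F\neq0$ and $t_1,\ldots,t_{n-1}\in R$, define integers
\[
a(B)=\log_q\big(\|F\|_{B^+}/\|F\|_B\big),\qquad b(B)=\#\{i<n: t_i\in B\},
\]
with the convention $a(R)=d$. Then $a\geq0$ and
\begin{equation}\label{eq-super}
a(B)\geq\sum_{B'^+=B}a(B').
\end{equation}
Indeed, after a field extension we may replace $F$ by a linear combination of its coordinates with the same norms on the discs involved. Each root then contributes a number in $[0,1]$ to $a(B)$. The contribution is $1$ if the root is within distance $q^{-j}$ of $c$, and $0$ if its distance is at least $q^{1-j}$. A root thus contributes to at most one $a(B')$, and in that case it contributes $1$ to $a(B)$.

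Let $Y$ be the set of tuples $(t_1,\ldots,t_{n-1},F)\in R^{n-1}\times V(R)$ such that
\begin{itemize}
\item the $t_i$ are distinct, and the coordinates of $F$ have no common root;
\item the coefficient of $t^d$ in $F$ has norm $1$;
\item no proper disc has $(a,b)=(d,n-1)$.
\end{itemize}

\begin{lemma}\label{lem-gas}
We have
\[
\EE N_K\leq(1-q^{-1})^{-2}\int_Y\frac{|\Delta(t_1,\ldots,t_{n-1})|\,|D(F)|}{\prod_{i<n}\|F(t_i)\|^3}\,dt\,dF.
\]
\end{lemma}

\begin{proof}
Let $M$ be the irreducible variety of $n$-marked maps $\PP^1\to\PP^2$ of degree $d$. It is the quotient by $G$ of an open subset of $(\PP^1)^n\times V$. The evaluation map $\ev\colon M\to(\PP^2)^n$ is \'etale at unramified maps, where $\mathcal N(-\sum t_i)=\cO(-1)$. So its critical values have measure zero, and the change of variables formula bounds $\EE N_K$ by the volume of $M(K)$ for the measure $\ev^*(|\omega|/\|y\|^3)^{\otimes n}$. By Lemma~\ref{lem-jac}, this measure is the quotient of
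\[
|\Delta(t_1,\ldots,t_n)|\,|D(F)|\prod_{i\leq n}\|F(t_i)\|^{-3}\,dt\,dF
\]
by the Haar measure for which $G(R)$ has volume $(1-q^{-1})(1-q^{-2})$.

Every orbit contains a point of $Y$ with $t_n=\infty$. To see this, move $t_n$ to $\infty$, rescale a sufficiently large ball to $R$, and normalize $F$. If a proper disc has $(a,b)=(d,n-1)$, rescale it to $R$ and normalize again. This process stops because $t_1\neq t_2$.

So the volume of $M(K)$ is at most that of $G(R)\cdot Y$ divided by that of $G(R)$. The set $Y$ is preserved by the stabilizer of $\infty$ in $G(R)$, and $G(R)$ is transitive on $\PP^1(K)$, which has volume $1+q^{-1}$. In the coordinate $1/t_n$, the density at $t_n=\infty$ is the stated integrand.
\end{proof}

\begin{definition}[Tree of a marked map]
For a point of $Y$, a \emph{leaf} is a maximal disc with $(a,b)=(0,1)$. Each $t_i$ lies in one leaf, which we label by $i$. The \emph{tree} $\cT$ consists of all discs that contain a leaf, with root $R$. A vertex is \emph{inner} if it is neither the root nor a leaf.
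\end{definition}

Products over $B$ below run over $\cT\setminus\{R\}$, and we abbreviate $a=a(B)$, $b=b(B)$. Put
\[
\delta(a)=3a(a-1)+\begin{cases}2&\text{if }0<a<d,\\0&\text{if }a=0\text{ or }a=d.\end{cases}
\]

\begin{proposition}\label{prop-lattice}
Fix the discs of $\cT$ and the function $a$ on them. The triples $F$ that occur with these data lie in a set of volume $\prod_Bq^{-3a(a+1)/2}$, and they satisfy $|D(F)|\leq\prod_Bq^{-\delta(a)}$.
\end{proposition}

\noindent The proof is given in the Appendix.

\subsection{Summing over trees}

\begin{theorem}\label{thm-trees}
There are positive numbers $\gamma_j$, for $j\in\mathbb Z/3$, depending only on $q$ and with sum $\gamma=2/q+O(q^{-2})$, such that
\[
\EE N_K\leq(1-q^{-1})^{-2}\sum_T\ \prod_{B\text{ inner}}\gamma_{b(B)}.
\]
Here $T$ runs over the abstract rooted trees with leaves labelled $1,\ldots,n-1$, and $b(B)$ is the number of leaves below $B$.
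\end{theorem}

\begin{proof}
Fix $T$ and the function $a$. Each disc has at most $q$ positions in its parent, and each $t_i$ ranges over its leaf. So the $t_i$ range over a set of volume at most $\prod_Bq^{1-b}$. By \eqref{eq-super}, $a$ vanishes on all discs inside a leaf. Therefore
\[
|\Delta|=\prod_Bq^{-b(b-1)/2},\qquad\prod_{i<n}\|F(t_i)\|^{-3}=\prod_Bq^{3ab}.
\]
By Proposition~\ref{prop-lattice}, the pair $(T,a)$ contributes at most $\prod_Bq^{\nu(B)}$ to the integral in Lemma~\ref{lem-gas}. With $\chi=b-3a$, the exponent is
\begin{align*}
\nu(B)&=1-b-\frac{b(b-1)}2+3ab-\frac{3a(a+1)}2-\delta(a)\\
&=-\frac{\chi(\chi+1)}2+\begin{cases}-1&\text{if }0<a<d,\\ \phantom{-}1&\text{otherwise.}\end{cases}
\end{align*}
For a leaf, $\nu=0$. An inner vertex with $a=0$ has $\chi\geq2$, and one with $a=d$ has $\chi\leq-3$ by the definition of $Y$. So an inner vertex has $\nu=-1$ if $\chi\in\{0,-1\}$, and otherwise
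\[
\nu\leq-\max\{2,\ \chi(\chi+1)/2-1\}.
\]
Let $\gamma_j$ be the sum of the resulting bounds for $q^\nu$ over all integers $\chi\equiv j$ modulo $3$. Summing over the functions $a$ gives the theorem.
\end{proof}

\begin{corollary}\label{cor-upper}
For large $q$ there is an $x=\log(3q/2e)+O(1/q)$ such that $\EE N_K\leq4e^{x+1}(n-1)!/x^{n-1}$ for all $d\geq2$.
\end{corollary}

\begin{proof}
Define $x>0$ by $\gamma\,(e^x+2)/3=1/e$. Consider rooted trees of height between $1$ and $h$ with labelled leaves, where every vertex that is not a leaf, including the root, has weight $\gamma_{b}$. Let $S_h$ be their exponential generating function, evaluated at $x$. Write $[\,\cdot\,]_j$ for the part of a power series with exponents congruent to $j$ modulo $3$. Since $[e^x]_j\leq(e^x+2)/3$ for every $j$,
\[
S_{h+1}\leq\sum_j\gamma_j\,[e^{x+S_h}]_j\leq\gamma\,\frac{e^x+2}3\,e^{S_h}=e^{S_h-1}.
\]
As $S_0=0$, we get $S_h\leq1$ for all $h$. So the exponential generating function of the sums in Theorem~\ref{thm-trees} is at most $e^{x+1}$ at $x$. This bounds each of its terms.
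\end{proof}

\section{The growth rate of the rational count}\label{sec-rate}

The dominant values $\chi=0$ and $\chi=-1$ above correspond to the two ways of charging a node. We now show that rigid trees account for the upper bound.

\begin{lemma}\label{lem-many}
Let $u_s$ be the number of isomorphism classes of rigid trees of degree $s$ that have a free point. Given $\varepsilon>0$, for all large $q$ there are arbitrarily large $s$ with
\[
u_s\geq\Big(\frac{q^2}{\log(3q/2e)+2\varepsilon}\Big)^{3s-1}.
\]
\end{lemma}

\begin{proof}
Put $x=\log(3q/2e)+\varepsilon$. A \emph{branch of type $0$} at a flag $(y,\ell)$ is a rigid tree with a free point $o$ over $y$ at which the tangent line is not $\ell$. A \emph{branch of type $1$} is defined in the same way, but with one extra mark on the component through $o$. Let $T_\sigma\in(0,\infty]$ be the sum of $(x/q^2)^{\deg Z}$ over the isomorphism classes of branches of type $\sigma$. It does not depend on the flag. Put $T=T_0+qT_1$.

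Let $\exp_h(T)=\sum_{j\leq h}T^j/j!$, and fix $h$ with $\exp_{h-1}(1)\geq e^{1-\varepsilon/2}$. We build branches of type $\sigma$ as follows. Choose the component through $o$, of degree $a\leq\lceil x\rceil$. On it, choose $j_0$ points at which to attach branches of type $0$ and $j_1$ points for branches of type $1$, with $j_0+j_1\leq h$. Then choose $b=3a-1+\sigma+j_0$ marks. The first $j_0$ nodes are charged to this component, and the others to the attached branches. Different choices give different branches. By Lemma~\ref{lem-count}, as $q\to\infty$,
\[
T_\sigma\geq(1-o(1))\sum_{j_0+j_1\leq h}\ \sum_{a=1}^{\lceil x\rceil}q^{3a-2}\,\frac{(x/q)^b}{b!}\,\frac{(qT_0)^{j_0}}{j_0!}\,\frac{(qT_1)^{j_1}}{j_1!}.
\]
Now $q^{3a-2-b}=q^{-1-\sigma-j_0}$ and $\sum_ax^b/b!=(1-o(1))\,e^x/3$. Hence
\[
q^\sigma T_\sigma\geq(1-o(1))\,\frac{e^x}{3q}\,\exp_h(T)=(1-o(1))\,\frac{e^{\varepsilon-1}}2\,\exp_h(T).
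\]
The tangent line of $\exp_h$ at $1$ gives $\exp_h(T)\geq\exp_{h-1}(1)\,T$. So, for large $q$, both $T_0$ and $qT_1$ are at least $\frac12e^{\varepsilon/4}T$. This forces $T=\infty$, and then $T_0=\infty$. But $T_0\leq\sum_ss(q+1)\,u_s\,(x/q^2)^{3s-1}$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm-rate}
Let $\varepsilon>0$ and let $q$ be large in terms of $\varepsilon$. Let $P_d$ be generic configurations in which $n/Q+o(n)$ points reduce to each point of $\PP^2(k)$. Then
\[
\limsup_{d\to\infty}\big(n!/N_K(P_d)\big)^{1/n}<\log(3q/2e)+\varepsilon.
\]
Random configurations almost surely satisfy this hypothesis, and also
\[
\liminf_{d\to\infty}\big(n!/N_K(P_d)\big)^{1/n}>\log(3q/2e)-\varepsilon.
\]
\end{theorem}

\begin{proof}
Random configurations satisfy the hypothesis by the law of large numbers. By Markov's inequality and the Borel--Cantelli lemma, almost surely $N_K(P_d)\leq d^2\,\EE N_K$ for large $d$. So the second inequality follows from Corollary~\ref{cor-upper}.

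For the first, put $x=\log(3q/2e)+\varepsilon/2$ and fix a small $\eta>0$. By Lemma~\ref{lem-many}, choose $s$, large in terms of $q$ and $\eta$, with $u_s\geq(q^2/x)^{3s-1}$. The image of the marks is one of at most $(3s)^Q$ multisets. So there is a set $\mathcal G$ of rigid trees of degree $s$ with a free point, all giving the same multiset, such that
\[
|\mathcal G|\geq\Big(\frac{q^2}{(1+\eta)x}\Big)^{3s-1}.
\]
The group $\mathbb F_{q^3}^\times/\mathbb F_q^\times$ acts simply transitively on $\PP^2(k)$. Let $m=\lfloor(1-\eta)n/(Q(3s-1))\rfloor$, and choose a sequence of $m$ trees from each of the $Q$ translates of $\mathcal G$. We call these trees \emph{blocks}. There are $|\mathcal G|^{mQ}$ choices. Together, the blocks have exactly $m(3s-1)$ marks over each point of $\PP^2(k)$.

Two rigid trees with free points can be joined by three lines. Attach a transversal line with three marks at each free point. Then connect these two lines by a \emph{middle line} with four marks, to which both of its nodes are charged. The result is a rigid tree with a free point on the middle line. Join the blocks one after another in this way, always continuing from the latest middle line.

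The joining lines carry at most $10mQ$ marks, which is less than $\eta n/(4Q)$ for large $s$. Remove the images of all the marks from the reduction of $P_d$. For large $d$, each point of $\PP^2(k)$ remains between $\eta n/(2Q)$ and $2\eta n/Q$ times, and the total is divisible by $3$. If $q\geq4C$, Proposition~\ref{prop-chain}(2) extends our tree, at the last middle line, to a rigid tree whose marks map onto the reduction of $P_d$.

From this tree, its set of middle lines, and the first line of the extension, we can undo the joins. This recovers the sequence of blocks up to the order of the first two. So at most $2d\binom d{mQ-1}$ sequences give isomorphic trees. Since $mQ\leq2d/s$, this number is at most $(1+\eta)^n$ for large $s$ and $d$. Corollary~\ref{cor-label} now gives
\[
\liminf_{d\to\infty}\Big(\frac{N_K(P_d)}{n!}\Big)^{1/n}\geq\frac1{(1+\eta)Q}\Big(\frac{q^2}{(1+\eta)x}\Big)^{1-\eta}.
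\]
Let $\eta\to0$, and note that $Qx/q^2<x+\varepsilon/2$ for large $q$.
\end{proof}

\begin{theorem}\label{thm-threshold}
If $d\to\infty$ and $8^d/q\to\lambda<\infty$, then $\EE N_K\to1+\lambda/6$.
\end{theorem}

\begin{proof}
We have $n=O(\log q)$ and $2^n/q\to\lambda/2$. By Theorem~\ref{thm-lift}, $\EE N_K$ is at least $Q^{-n}\sim q^{-2n}$ times the number of rigid trees of degree $d$ with labelled marks. By Lemma~\ref{lem-count}, there are $(1+o(1))q^{2n}$ with one component. For a tree with two components, choose the set of $3a$ labels on the charged component, where $0<a<d$. There are $(1+o(1))2^n/3$ such sets. Choosing the uncharged component with its marks, the node on it, and the charged component with its marks gives
\[
(1+o(1))\,q^{2(n-3a)}\cdot q\cdot q^{3a-2}\cdot q^{3a}=(1+o(1))\,q^{2n-1}
\]
trees for each set. Hence $\liminf\EE N_K\geq1+\lambda/6$.

For the upper bound, sort the trees in Theorem~\ref{thm-trees} by the number $r$ of vertices that are not leaves. The tree with $r=1$ contributes $1$. Those with $r=2$ contribute at most $\gamma(2^{n-1}+2)/3$, which tends to $\lambda/6$. For $r\geq3$ there are at most $4^rr^n$ trees, each of weight at most $\gamma^{r-1}$. Since $\gamma=O(2^{-n})$ and $r/2^{r-1}\leq0.91^r$ for $r\geq3$, their total contribution tends to $0$.
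\end{proof}

\appendix
\section{Two lattice computations}

\subsection{The order of vanishing of $D$}
The polynomial $D$ cuts out the cuspidal curves. The orders $\delta(a)$ agree with the boundary coefficients in Pandharipande's formula for that divisor \cite{Pa}. We give a direct proof of what we need.

\begin{lemma}\label{lem-order}
Let $0\leq a\leq d$ and $F=\sum_jz^{\max(a-j,0)}f_jt^j$, where $z$ and the coordinates of the vectors $f_j$ are indeterminates. Then $z^{\delta(a)}$ divides $D(F)$.
\end{lemma}

\begin{proof}
The case $a=0$ is trivial. For $a=d$, the triple $F$ arises from $\sum f_jt^j$ by a substitution of determinant $z$. This multiplies an invariant of degree $6d-6$ by $z^{3d(d-1)}$.

Let $0<a<d$ and work over $A=\mathbb Q(f_0,\ldots,f_d)[[z]]$. As $F\wedge F'\neq0$ modulo $z$, the vectors $\xi_1,\ldots,\xi_4$ are independent modulo $z$. Let $\Xi$ be their span. By \eqref{eq-D}, $D(F)$ is a unit times the determinant of the map of free modules
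\[
W_F\colon V(A)/\Xi\longrightarrow A[t]_{<n}.
\]
Let $I=(z,t)$, and let $L\subset V(A)$ consist of the triples with entries in $I^a$. It has colength $3a(a+1)/2$. Since $\xi_2=F'\notin L$, its image in $V(A)/\Xi$ has colength at most $3a(a+1)/2-1$.

For $H\in L$ we have $W_F(H)\in I^{3a-1}$. Modulo $z$, both $F$ and $H$ are divisible by $t^a$, so $W_F(H)$ is divisible by $t^{3a}$. Therefore $W_F(L)$ has colength at least $3a(3a-1)/2+1$. The valuation of $D(F)$ is the difference of the two colengths, which is at least $3a(a-1)+2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-lattice}}
The volume computation is a case of the Hoskin--Deligne formula for complete ideals. We need an explicit basis, so we prove it directly.

List the discs of $\cT$ by non-decreasing radius, repeating $B$ as often as $a(B)$ exceeds the sum of $a$ over its children in $\cT$. By \eqref{eq-super}, this gives a list $B_1,\ldots,B_d$ in which exactly $a(B)$ terms are contained in $B$. Write $B=c_B+\rho_BR$ with $\rho_B$ a power of $\pi$ and $c_R=0$, and abbreviate $c_i=c_{B_i}$, $\rho_i=\rho_{B_i}$. For $B\in\cT$ we have $\|F\|_B=\prod_i\diam(B\cup B_i)$. So the coordinates of $F$ lie in
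\[
\Lambda=\Big\{H\in K[t]_{\leq d}:\ \|H\|_B\leq\prod_i\diam(B\cup B_i)\ \text{ for all }B\in\cT\Big\}.
\]
For $1\leq j\leq d+1$ let $M_j=\prod_{i<j}(t-c_i)$, and put
\[
E_j=M_j\prod_{i\geq j}\begin{cases}\rho_i&\text{if }B_i\supseteq B_j,\\t-c_i&\text{otherwise.}\end{cases}
\]
Each $E_j$ lies in $\Lambda$. We claim that they form a basis. Suppose $H\in\Lambda$ is divisible by $M_j$, with $j\leq d$. For $i<j$ we have $\|t-c_i\|_{B_j}=\diam(B_i\cup B_j)$. Hence
\[
|(H/M_j)(c_j)|\leq\|H/M_j\|_{B_j}\leq\prod_{i\geq j}\diam(B_i\cup B_j)=|(E_j/M_j)(c_j)|.
\]
Subtracting an $R$-multiple of $E_j$ makes $H$ divisible by $M_{j+1}$. At the end an $R$-multiple of $E_{d+1}=M_{d+1}$ remains, which proves the claim. The $E_j$ are triangular with respect to the basis $M_j$ of $R[t]_{\leq d}$. So $\Lambda$ has volume
\[
\prod_{i\geq j}\diam(B_i\cup B_j)=\prod_Bq^{-a(a+1)/2},
\]
and the first assertion follows.

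For the second, introduce an indeterminate $z_B$ for each $B\in\cT\setminus\{R\}$. Write $c_B=c_{B^+}+s_B\rho_{B^+}$ with $s_B\in R$. Starting from $\rho_R(z)=1$ and $c_R(z)=0$, define
\[
\rho_B(z)=z_B\,\rho_{B^+}(z),\qquad c_B(z)=c_{B^+}(z)+s_B\,\rho_{B^+}(z).
\]
Expand $F$ in the basis $E_j$, and replace each $\rho_i$ and $c_i$ by these polynomials. We obtain $F(z)\in V(R[z])$, which becomes $F$ when every $z_B$ equals $\pi$.

If $B_i\subseteq B$, then $\rho_i(z)$ and $t-c_i(z)$ both lie in the ideal $(z_B,\,t-c_B(z))$. So the coordinates of $F(z)$ lie in the $a(B)$-th power of this ideal. Since $D$ is invariant under translation of $t$, Lemma~\ref{lem-order} shows that $z_B^{\delta(a(B))}$ divides $D(F(z))$ in $R[z]$. The $z_B$ are distinct variables, so the product of these powers divides $D(F(z))$ as well. Setting every $z_B$ equal to $\pi$ finishes the proof. \qed

\end{document}
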